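\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumitem}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sm}{\setminus}

\title{A discretisation theorem for the decomposition threshold of every graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\delta_F$ be the minimum degree threshold for $F$-decompositions and let $\delta_F^*$ be its fractional version. Glock, K\"uhn, Lo, Montgomery and Osthus showed that if $\chi(F)\ge5$, then $\delta_F$ is either $\delta_F^*$ or one of two other values. We prove a discretisation theorem for all chromatic numbers, including $3$ and $4$. For every non-bipartite graph $F$:
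\begin{enumerate}[label=(\roman*)]
\item $\delta_F=\max\{\delta_F^*,\lambda(F)\}$, where $\lambda(F)$ is a rational number that can be computed exactly from $F$;
\item $\lambda(F)$ lies in a finite set which depends only on $\chi(F)$.
\end{enumerate}
For graphs with a vertex of odd degree we find all values that $\delta_F$ takes when it differs from $\delta_F^*$. There are exactly six for $\chi(F)=3$ and exactly six for $\chi(F)=4$. The main step is a topological argument which bounds the number of non-negative eigenvalues of an extremal divisibility barrier.
\end{abstract}

\maketitle

\section{Introduction}

An \emph{$F$-decomposition} of a graph $G$ is a partition of $E(G)$ into copies of $F$. Let $g=\gcd(F)$ be the greatest common divisor of the degrees of $F$. A graph $G$ with an $F$-decomposition is \emph{$F$-divisible}, meaning that $e(F)$ divides $e(G)$ and $g$ divides every degree of $G$. Wilson~\cite{W} proved the converse for large complete graphs. We are interested in how far the minimum degree can be lowered before the converse fails.

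The \emph{threshold} of a property is the least $\delta\ge0$ such that, for each $\mu>0$, all sufficiently large graphs $G$ with $\delta(G)\ge(\delta+\mu)|G|$ have the property. A \emph{packing} is a set of edge-disjoint copies of $F$. Following~\cite{GKLMO}, we consider the thresholds of the following properties.
\begin{itemize}
\item $\delta_F$: if $G$ is $F$-divisible, then it has an $F$-decomposition.
\item $\delta_F^*$: if $G$ is $F$-divisible, then its copies of $F$ can be given non-negative weights so that every edge has total weight $1$.
\item $\delta_F^e$: every edge lies in a copy of $F$.
\item $\delta_F^{vx}$: whenever $g\mid d_G(x)$, some packing covers all edges at $x$.
\item $\delta_F^\eta$: some packing covers all but at most $\eta|G|^2$ edges.
\end{itemize}
Put $\delta_F^{0+}:=\sup_{\eta>0}\delta_F^\eta$ and $\chi:=\chi(F)$. Building on~\cite{BKLO}, Glock, K\"uhn, Lo, Montgomery and Osthus~\cite{GKLMO} proved that $\delta_F\le\max\{\delta_F^{0+},1-1/(\chi+1)\}$, and that
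\begin{equation}\label{eq:old}
\delta_F\in\{\delta_F^*,\ 1-1/\chi,\ 1-1/(\chi+1)\}\qquad\text{if }\chi\ge5,
\end{equation}
where $\delta_F^*$ may be replaced by $\max\{\delta_F^{0+},\delta_F^e\}$. They also determined $\delta_F$ for bipartite $F$. For $\chi\in\{3,4\}$ they obtained only the upper bound, and they suggested that the minimum degree needed to build absorbers may then take many different values. From now on, $F$ is non-bipartite and has no isolated vertices.

\subsection{Discretising the threshold for arbitrary graphs}
We will express $\delta_F$ in terms of $\delta_F^*$ and one divisibility parameter, which we now define.

A \emph{template} is a finite graph $R$ in which loops are allowed. A \emph{weighting} is a probability measure on $V(R)$. The \emph{degree} of $R$ is
\[\rho(R):=\max_w\min_{x\in V(R)}w(N_R(x)),\]
where $w$ ranges over all weightings. For $X\subseteq V(R)$, the degree of the pair $(R,X)$ is defined in the same way, with $w(X)$ included in the minimum.

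A vector in $\Z^{E(R)}$ is \emph{$F$-divisible} if $e(F)$ divides its sum and $g$ divides its sum at each vertex, where loops count twice at their vertex. Every homomorphism $h\colon F\to R$ gives such a vector $h(F)$, which counts the preimages of each edge.
\begin{itemize}
\item $R$ is an \emph{edge barrier} for $F$ if the vectors $h(F)$ do not generate the group of $F$-divisible vectors.
\item $(R,X)$ is a \emph{vertex barrier} for $F$ if the vectors $\sum_{u\in N_F(v)}\one_{h(u)}$ do not generate the group of vectors in $\Z^X$ with sum divisible by $g$. Here $v\in V(F)$, and $h\colon F-v\to R$ is a homomorphism with $h(N_F(v))\subseteq X$.
\end{itemize}
Let $\lambda(F)$ be the supremum of the degrees of all barriers of either kind.

\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that the following hold for every graph $F$ with $\chi:=\chi(F)\ge3$.
\begin{enumerate}[label=\rm(\roman*)]
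\item $\delta_F=\max\{\delta_F^{0+},\delta_F^e,\lambda(F)\}=\max\{\delta_F^*,\lambda(F)\}$.
\item $\lambda(F)$ is the degree of a barrier with at most $C\chi$ vertices. If $\lambda(F)>3/4$, then $\lambda(F)=1-1/k$ for some integer $k\le\chi+1$.
\item $\delta_F\in\{\delta_F^*\}\cup D_\chi$, where $D_\chi$ is a finite set of rationals depending only on $\chi$.
\end{enumerate}
\end{theorem}

The constant $C$ is effective. Deciding whether a template is a barrier is linear algebra over $\Z$, and its degree is the value of a linear program. So $\lambda(F)$ can be computed exactly, and Theorem~\ref{thm:main} determines $\delta_F$ from $\delta_F^*$ for every non-bipartite graph. Since $\delta_F^{0+}\ge1-1/(\chi-1)$, it also contains \eqref{eq:old} and the upper bound of~\cite{GKLMO} for these graphs.

\subsection{Explicit values}
Unless all degrees of $F$ are even, only a handful of templates need to be tested (see Corollary~\ref{cor:odd}), and we can say exactly which values occur.

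\begin{theorem}\label{thm:values}
Let $E_\chi$ be the set of values of $\delta_F$ over all $\chi$-chromatic graphs $F$ which have a vertex of odd degree and satisfy $\delta_F\ne\delta_F^*$. Then
\[E_3=\Big\{\frac47,\frac35,\frac23,\frac7{10},\frac57,\frac34\Big\}\qquad\text{and}\qquad
E_4=\Big\{\frac7{10},\frac{12}{17},\frac57,\frac8{11},\frac34,\frac45\Big\}.\]
\end{theorem}

Granet, Horsley and Santrio~\cite{GHS} determined $\delta_F^{0+}$ for a range of $3$-chromatic graphs. They noted that, beyond odd cycles, the absorption results needed to deduce $\delta_F$ were not available. Theorem~\ref{thm:main} supplies them. For instance, they showed that $\delta_F^{0+}=2/3$ for $3$-chromatic wheels, and we deduce the following.

\begin{cor}\label{cor:wheel}
If $F$ is a wheel whose rim has even length, then $\delta_F=2/3$.
\end{cor}

\subsection{Related work}
Much recent progress concerns the fractional threshold. Delcourt and Postle~\cite{DP} proved Nash-Williams' conjecture, so $\delta_{K_3}=3/4$. In contrast, Delcourt, Henderson, Lesgourgues and Postle~\cite{DHLP} showed that $\delta_{K_r}>1-1/(r+1)$ for all $r\ge4$. The thresholds of all odd cycles are now known~\cite{GH,GHS,HHW}.

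The distinction between space and divisibility barriers comes from the work of Keevash and Mycroft~\cite{KM} on matchings. Theorem~\ref{thm:main}(i) is analogous to Lang's theorem on tilings~\cite{L}, and we follow Lang in passing to blow-ups of random samples. Blow-ups are also used to embed absorbers in~\cite{HP}. The idea of turning an integral decomposition into an absorber is due to Keevash~\cite{K}, see also~\cite{DKP}. The quadratic form in Section~\ref{sec:edge} is that of Motzkin and Straus~\cite{MS}. A different link between eigenvalues and the topology of dense graphs appears in~\cite{ABM}.

\section{Overview of the proofs and organisation of the paper}

Section~\ref{sec:tools} collects notation and the results that we quote. In Section~\ref{sec:abs} we prove Theorem~\ref{thm:main}(i). By~\cite{GKLMO}, the task is to find absorbers. We build them in a blow-up of a random sample of the host graph, using the fact that this sample is not a barrier.

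The main difficulty is that barriers can be arbitrarily large, so their degrees could in principle be dense in an interval. We show that every barrier can be replaced by a bounded one with no loss at all in degree. For vertex barriers this follows by averaging (Section~\ref{sec:vertex}).

Edge barriers are treated in Section~\ref{sec:edge}. An edge barrier is certified by a function $\phi$ on its edges. In a minimal barrier, $\phi(xy)$ can be written as $p(x)+p(y)$ on each smaller subgraph of at least the same degree, in exactly two ways, but these local solutions do not fit together. Apart from a few explicit templates, this means that the poset of such subgraphs is not simply connected. We compare this poset with a sphere whose dimension is governed by the non-negative eigenvalues of the barrier. So there are few such eigenvalues, and it follows that the barrier is obtained from a bounded graph by replacing vertices with cliques. Finally, homomorphisms from $F$ cannot distinguish a clique of order at least $\chi$ from a loop.

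Theorem~\ref{thm:values} and Corollary~\ref{cor:wheel} are proved in Section~\ref{sec:examples}.

\section{Notation and tools}\label{sec:tools}

We identify a graph with the indicator vector of its edge set, and extend functions on edges linearly to vectors. We write $N[x]$ for the closed neighbourhood of $x$. Let $\lambda_V$ and $\lambda_E$ be the suprema of the degrees of vertex and edge barriers for $F$. Taking $R=K_{\chi-1}$ and $|X|=\chi-2$ shows that $\lambda_V\ge1-1/(\chi-1)\ge1/2$.

\subsection{Null functions}
A function $\phi\colon E(R)\to\Q/\Z$ is \emph{null} if $\phi(h(F))=0$ for every homomorphism $h\colon F\to R$. A \emph{potential} for $\phi$ is a function $p\colon V(R)\to\Q/\Z$ with $\phi(xy)=p(x)+p(y)$ for all edges $xy$. We call $\phi$ \emph{trivial} if $\phi(xy)=c+b(x)+b(y)$, where $e(F)c=0$ and $gb=0$. As $g\mid2e(F)$, this is equivalent to having a potential $p$ such that
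\begin{equation}\label{eq:triv}
gp\text{ is constant}\qquad\text{and}\qquad 2e(F)p=0.
\end{equation}
Similarly, $\alpha\colon X\to\Q/\Z$ is \emph{null} if $\sum_{u\in N_F(v)}\alpha(h(u))=0$ for all $v,h$ as in the definition of a vertex barrier. It is \emph{trivial} if it is constant and $g\alpha=0$.

The $F$-divisible vectors form the kernel of a homomorphism to $\Z_{e(F)}\times\Z_g^{V(R)}$, so the functions which vanish on all of them are precisely the trivial ones. Every subgroup of $\Z^d$ is determined by the homomorphisms to $\Q/\Z$ which vanish on it. Hence \emph{$R$ is an edge barrier if and only if it carries a non-trivial null function.} The same holds for vertex barriers.

\begin{fact}\label{fact:unloop}
Let $m\ge3$. Replacing each looped vertex of a barrier by a clique of order $m$ gives a loopless barrier, and lowers the degree by at most $1/m$.
\end{fact}

\begin{proof}
Split the weights evenly and pull back a non-trivial null function. The result is null. It is non-trivial, because any potential for it is constant on each new clique.
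\end{proof}

The \emph{alternating sum} of a closed walk $z_1z_2z_3z_4$ is $\phi(z_1z_2)-\phi(z_2z_3)+\phi(z_3z_4)-\phi(z_4z_1)$. It is zero if $\phi$ has a potential.

\begin{fact}\label{fact:clique}
Let $R=K_k$ with $k\ge4$. If all $4$-cycles have alternating sum zero, then $\phi$ has a potential $p$. If also $3\phi=0$, then we can ensure that $3p=0$.
\end{fact}

\begin{proof}
Fix a vertex $x$. The value of $\phi(xy)+\phi(xy')-\phi(yy')$ is the same for all triangles $xyy'$. Choose $p(x)$ so that $2p(x)$ equals this value, with $3p(x)=0$ if $3\phi=0$. Put $p(y):=\phi(xy)-p(x)$ for $y\ne x$.
\end{proof}

\subsection{Degrees}
By the minimax theorem,
\begin{equation}\label{eq:minimax}
\rho(R)=\min_u\max_{x\in V(R)}u(N(x)),
\end{equation}
where $u$ ranges over weightings. In particular, a weighting which gives all neighbourhoods the same weight is optimal.

Let $T(k;a,b)$ consist of disjoint cliques $K,A,B$ of orders $k,a,b$, together with all edges between $K$ and $A\cup B$. We call $A$ and $B$ its \emph{sides}. A side of order $\infty$ is by convention a single looped vertex. For $a,b\ge2$ put $\sigma:=1/(a-1)$ and $\tau:=1/(b-1)$. Give each vertex of $K$ weight $1+\sigma+\tau$, and spread weights $1+\sigma$ and $1+\tau$ evenly over $A$ and $B$. Every neighbourhood then misses weight $1+\sigma+\tau$, so
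\begin{equation}\label{eq:T}
\frac1{1-\rho(T(k;a,b))}=k+1+\frac1{1+\sigma+\tau}.
\end{equation}
We call $T(k;a,b)$ \emph{standard} if $k\in\{1,2\}$ and $a,b\in\{2,\dots,\chi-1,\infty\}$.

\subsection{Quoted results}
An \emph{absorber} for a graph $H$ is a graph $A$ in which $V(H)$ is independent, such that $A$ and $A\cup H$ both have $F$-decompositions. If $H$ is a star with centre $x$ and $g$ edges, a \emph{neighbourhood-absorber} for $H$ is defined in the same way, except that each of $A$ and $A\cup H$ only needs a packing which covers its edges at $x$.

The five parts of the next theorem are, in order, Corollaries~11.4 and~14.13(i), Lemma~11.1 with Proposition~11.2, Lemma~14.6 with Proposition~14.2, Theorem~7.1, and Lemma~5.11 of~\cite{GKLMO}.

\begin{theorem}[\cite{GKLMO}]\label{thm:tools}
In the following, $\mu>0$ and $G$ is a graph of sufficiently large order $n$.
\begin{enumerate}[label=\rm(\alph*)]
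\item $\max\{\delta_F^{0+},\delta_F^e\}\le\delta_F^*\le\delta_F$ and $\delta_F^e\le\delta_F^{vx}\le\min\{\delta_F,1-1/\chi\}$.
\item If $\delta(G)\ge(1/2+\mu)n$, then $G$ can be made $F$-divisible by deleting at most $\mu n$ edges at each vertex.
\item Let $\delta\ge\max\{\delta_F^{0+},\delta_F^e\}$. Suppose that for all $\mu$, every $G$ with $\delta(G)\ge(\delta+\mu)n$ contains a neighbourhood-absorber of order $O_{F,\mu}(1)$ for each $g$-edge star with vertices in $V(G)$. Then $\delta_F^{vx}\le\delta$.
\item Let $\delta\ge\max\{\delta_F^{0+},\delta_F^{vx}\}$. Suppose that for all $\mu$ and $m$, every $G$ with $\delta(G)\ge(\delta+\mu)n$ contains an absorber of order $O_{F,\mu,m}(1)$ for each $F$-divisible subgraph of order at most $m$. Then $\delta_F\le\delta$.
\item Let $\delta=\max\{\delta_F^{0+},\delta_F^{vx}\}$, let $\delta(G)\ge(\delta+2\mu)n$ and let $U$ be a set of $\lfloor\mu n\rfloor$ vertices. Suppose that every vertex has at least $(\delta+\mu)|U|$ neighbours in $U$, and that $g\mid d_G(x)$ for all $x\notin U$. Then some packing covers all edges outside $G[U]$.
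\end{enumerate}
\end{theorem}

We also use the theorem of Erd\H os~\cite{E} that, for fixed $N,t,c>0$ and large $n$, every set of $cn^N$ ordered $N$-tuples from $[n]$ contains a product of $N$ sets of size $t$.

\section{Lower bounds and absorbers}\label{sec:abs}

\begin{prop}\label{prop:lower}
We have $\lambda_V\le\delta_F^{vx}$ and $\lambda_E\le\delta_F$.
\end{prop}

\begin{proof}
By Fact~\ref{fact:unloop} it suffices to consider a loopless barrier, of degree $\rho$ say. Fix a non-trivial null function on it. Let $m$ be a common multiple of $g$, $e(F)$ and the orders of the values of this function. Given small $\mu>0$, let $G$ be a large blow-up of the barrier whose classes have linear size and whose proportions are close to an optimal weighting, so that $\delta(G)\ge(\rho-\mu)|G|$.

For a vertex barrier $(R,X)$ with function $\alpha$, choose $y\in\Z^X$ with sum divisible by $g$ and $\alpha(y)\ne0$. Join a new vertex $x$ to all but at most $m$ vertices of each class in $X$, so that its numbers of neighbours are congruent to $y$ modulo $m$. Then $g\mid d(x)$, but no packing covers the edges at $x$. Hence $\rho\le\delta_F^{vx}$.

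For an edge barrier $R$ with function $\phi$, we may assume that $\rho>1/2$. Choose an $F$-divisible vector $J$ with $\phi(J)\ne0$, and a representative in each class of $G$. For each edge $ij$ of $R$, take a number of copies of $K_{m,m}$ between the classes $i$ and $j$ which is congruent to $-J_{ij}$ modulo $m$. Each copy contains the two representatives, and all copies are otherwise disjoint. Delete the edges between representatives and call the resulting graph $H$. Then $H$ is $F$-divisible and, pulling $\phi$ back to $G$, we have $\phi(H)=\phi(J)\ne0$.

By Theorem~\ref{thm:tools}(b), $G-H$ has an $F$-divisible spanning subgraph $G'$ with $\delta(G')\ge(\rho-2\mu)|G|$. The function $\phi$ is non-zero on $G'$ or on $G'\cup H$, and that graph has no $F$-decomposition.
\end{proof}

\begin{lemma}\label{lem:upper}
We have
\[{\rm(i)}\ \ \delta_F^{vx}\le\max\{\delta_F^{0+},\delta_F^e,\lambda_V\},\qquad\quad{\rm(ii)}\ \ \delta_F\le\max\{\delta_F^{0+},\delta_F^e,\lambda(F)\}.\]
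\end{lemma}

\begin{proof}
Let $\delta$ be the relevant right-hand side, and let $G$ be large with $\delta(G)\ge(\delta+\mu)|G|$. Let $H$ be a graph of bounded order on $U\subseteq V(G)$. In (i), $H$ is a $g$-edge star, and in (ii) it is $F$-divisible. By Theorem~\ref{thm:tools}(c) and (d), it suffices to find a neighbourhood-absorber or an absorber, respectively, of bounded order.

Let $N$ be a large constant. By Chernoff's bound, for at least half of the $N$-tuples of distinct vertices outside $U$, every vertex of $U$ and of the tuple has at least $(\delta+\mu/2)N$ neighbours in the tuple. A constant proportion of these tuples induce the same graph $R$ on $[N]$ and the same neighbourhood $X_x\subseteq[N]$ for each $x\in U$.

Let $B$ be the blow-up of $R$ with infinite classes $V_1,\dots,V_N$, together with the independent set $U$, where $x\in U$ is joined to the classes in $X_x$. By the theorem of Erd\H os, each fixed finite subgraph of $B$ embeds into $G$ with $U$ fixed, provided that $G$ is large. There are only boundedly many possibilities for $(B,H)$, so it suffices to find a finite (neighbourhood-)absorber in $B$.

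For $x\in V_i$ put $X_x:=N_R(i)$. A vertex is \emph{new} if it lies outside $U$ and has not been used so far. The \emph{profile} of an edge vector at $x$ lists its sums over the edges from $x$ to $V_1,\dots,V_N$. Lifting copies and homomorphisms to $B$ gives the following.
\begin{enumerate}[label=(B\arabic*)]
\item Since $\delta\ge\delta_F^e$, every edge $e$ of $B\cup H$ lies in a copy of $F$ in $B+e$ whose other vertices are new.
\item Since $\delta\ge\lambda_V$, every vector in $\Z^{X_x}$ with sum divisible by $g$ is a signed sum of profiles at $x$ of copies of $F$ which contain $x$ and are otherwise new.
\item In (ii), since $\delta\ge\lambda_E$, every $F$-divisible vector on $R$ is a signed sum of projections of new copies of $F$.
\end{enumerate}

We build two packings $\mathcal F^+$ in $B\cup H$ and $\mathcal F^-$ in $B$, and keep track of
\[J:=H+\sum\mathcal F^--\sum\mathcal F^+.\]
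The entries of $J$ lie in $\{0,\pm1\}$. In each move below we add a packing to $\mathcal F^+$, to $\mathcal F^-$, or to both. Every edge $e$ added to $\mathcal F^\pm$ will either satisfy $J_e=\pm1$ or have an endpoint which was new before the move. So $\mathcal F^+$ and $\mathcal F^-$ remain packings.

\smallskip\noindent\emph{Step 1: the edges of $H$.} Using (B1), add to $\mathcal F^+$ one copy of $F$ through each edge of $H$. Now $J$ vanishes inside $U$.

\smallskip\noindent\emph{Step 2: the edges at $U$.} Consider each $x\in U$ in turn, or only the centre of $H$ in (i). By (B2), we can add copies so that the profile of $J$ at $x$ is zero. The edges at $x$ in the support of $J$ then form pairs $xy,xy'$, where $J_{xy}=1$, $J_{xy'}=-1$ and $y,y'$ lie in the same class. For each pair, add to $\mathcal F^+$ a copy through $xy$ given by (B1), and add to $\mathcal F^-$ the same copy with $y'$ in place of $y$. Now $J$ vanishes on all edges at $x$.

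In (i), the union of all copies, with the edges of $H$ removed, is the required neighbourhood-absorber. We continue with (ii), where $J$ is $F$-divisible throughout.

\smallskip\noindent\emph{Step 3: the projection.} By (B3), we can add new copies so that $J$ projects to zero on $R$.

\smallskip\noindent\emph{Step 4: the profiles.} Choose a new vertex $b_i$ in each class $V_i$. Suppose that we add a copy through $x\in V_i$, as in (B2), to one packing, and the same copy with $b_i$ in place of $x$ to the other. This changes only the profiles at $x$ and $b_i$, and leaves the projection unchanged. So by (B2) we can make all profiles zero, except perhaps those at $b_1,\dots,b_N$. These are then zero by Step~3.

\smallskip\noindent\emph{Step 5: alternating cycles.} Let $ij\in E(R)$, and let $x,x'\in V_i$ and $y,y'\in V_j$ be distinct. We claim that there are two packings, on these and new vertices, which cover the same edges except that one covers $xy,x'y'$ and the other covers $xy',x'y$.

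We use the grid from~\cite[Lemma~10.5]{GKLMO}. By (B1) we may write $V(F)=\{f_0,\dots,f_\ell\}$, where $f_0f_\ell\in E(F)$ and some homomorphism $h\colon F\to R$ has $h(f_0)=i$ and $h(f_\ell)=j$. For $s,t\in\Z_\ell$ take a new vertex $z_{st}\in V_{h(f_{s+t})}$. Each row and each column carries a copy of $F-f_\ell$ with $z_{st}$ as $f_{s+t}$. Replace $z_{00}$ by $x$ in its row and by $x'$ in its column. Completing all rows with $y$ and all columns with $y'$ gives one packing. Exchanging $y$ and $y'$ gives the other.

Since all profiles vanish, $J$ splits into edge-disjoint cycles $x_1y_1\dots x_ky_k$, each between two classes, in which the edges $x_sy_s$ are positive and the others are negative. For each such cycle take a new vertex $y^*$ in the class of $y_1$. For every $s\in\Z_k$ apply the claim, adding to $\mathcal F^+$ the packing which covers $x_sy_s,x_{s+1}y^*$, and to $\mathcal F^-$ the one which covers $x_sy^*,x_{s+1}y_s$. This removes the cycle from $J$.

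\smallskip
At the end $J=0$, so $\bigcup\mathcal F^-$ is an absorber for $H$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Combine Proposition~\ref{prop:lower}, Lemma~\ref{lem:upper}(ii) and Theorem~\ref{thm:tools}(a).
\end{proof}

\section{Vertex barriers}\label{sec:vertex}

\begin{lemma}\label{lem:vertex}
The value $\lambda_V$ is the degree of a vertex barrier $(R,X)$ such that either
\begin{enumerate}[label=\rm(\alph*)]
\item $R=K_k$, where $k\le\chi$ and $|X|\ge k-1$, or
\item $R$ is a standard template $T(1;a,b)$ and $X$ is the union of its sides.
\end{enumerate}
In both cases the degree of $(R,X)$ equals $\rho(R)$.
\end{lemma}

\begin{proof}
The last statement holds because $X$ contains a neighbourhood. There is a barrier of type (a) with $k=\chi-1$. So it suffices to replace each loopless vertex barrier $(R,X)$ of degree $\rho>1/2$ by one of type (a) or (b) of degree at least $\rho$. Let $w$ be an optimal weighting and let $\alpha$ be a non-trivial null function. The restriction of $\alpha$ to any subgraph is again null.

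Suppose first that $\alpha$ is non-trivial on some maximal clique $Q$ of $R[X]$. No vertex lies in $X$ and in all the sets $N(y)$ with $y\in Q$, so $(|Q|+1)(1-\rho)\ge1$. Hence, if $Q$ has a common neighbour $z$, then $(R[Q\cup\{z\}],Q)$ is a barrier of degree at least $\rho$. If it has none, then $|Q|(1-\rho)\ge1$ and $(R[Q],Q)$ is such a barrier.

In both cases we have a barrier $(K_k,Q)$ with $|Q|\ge k-1$. Suppose that $k>\chi$, and let $y,y'\in Q$ be distinct. Given $v\in V(F)$, map $F-v$ to $K_k-y'$ so that $N_F(v)$ goes into $Q$ and some neighbour of $v$ goes to $y$. Moving this neighbour to $y'$ shows that $\alpha(y)=\alpha(y')$. So $\alpha$ is constant on $Q$ and $d_F(v)\alpha=0$ for all $v$, a contradiction.

Now suppose that $\alpha$ is trivial on all maximal cliques of $R[X]$. Then $g\alpha=0$, and $\alpha$ is constant on each component of $R[X]$. Choose maximal cliques $A,B$ of $R[X]$ in two components on which $\alpha$ differs. They have order at least $2$, since $\rho>1/2$. Put $\sigma:=1/(|A|-1)$, $\tau:=1/(|B|-1)$ and
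\[s(z):=\sigma|N(z)\cap A|+\tau|N(z)\cap B|.\]
The $w$-average of $s$ is at least $\rho(2+\sigma+\tau)$. On the other hand, $s\le1$ on $X$ and $w(X)\ge\rho$. So some $z\notin X$ satisfies $(1-\rho)(s(z)-1)\ge\rho(2+\sigma+\tau)-1$. If $z$ has $a$ neighbours in $A$ and $b$ in $B$, this says that
\[1<\frac\rho{1-\rho}\le\frac{\sigma a+\tau b}{1+\sigma+\tau}.\]
As $\sigma a\le1+\sigma$ and $\tau b\le1+\tau$, we obtain $a,b\ge2$.

In the range $\sigma\le1/(a-1)$, $\tau\le1/(b-1)$, the last fraction is at most $2\le\min\{a,b\}$, so it is non-decreasing in $\sigma$ and $\tau$. Replacing $\sigma,\tau$ by their upper bounds and using \eqref{eq:T} gives $\rho\le\rho(T(1;a,b))$. Thus $z$ and its neighbours in $A\cup B$ form a barrier of degree at least $\rho$.

Finally, contract each side of order at least $\chi$ to a looped vertex. The function $\alpha$ is constant on each side. Every homomorphism to the contracted template lifts, by means of a $\chi$-colouring of $F$. So we obtain a barrier of type (b), and the degree does not decrease.
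\end{proof}

\section{Edge barriers}\label{sec:edge}

Consider a loopless edge barrier of degree greater than $\lambda_V$, with a non-trivial null function $\phi$. Among its induced subgraphs on which $\phi$ is non-trivial, choose one of maximum degree and, subject to this, of minimum order. Call it $R$. We keep $R$ and $\phi$ fixed until Section~\ref{sec:finish}.

Write $V:=V(R)$ and $\rho:=\rho(R)>\lambda_V\ge1/2$, and let $M$ be the adjacency matrix of $R$. A non-empty set $S\subseteq V$ is \emph{dense} if $\rho(R[S])\ge\rho$. Let $K$ be the set of vertices $x$ with $N[x]=V$.

\subsection{Dense sets}
By the choice of $R$, the function $\phi$ is trivial on every dense set $S\ne V$. Any two vertices of $S$ have a common neighbour in $S$, so $R[S]$ is connected and contains a triangle. Hence $\phi$ has exactly two potentials on $S$. They differ by the constant $1/2$, and both satisfy \eqref{eq:triv}.

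\begin{lemma}\label{lem:dense}
The following hold.
\begin{enumerate}[label=\rm(\roman*)]
\item If $S$ is dense and $x\in S$, then $S\cap N[x]$ is dense. In particular, every maximal clique of $R$ is dense.
\item If maximal cliques $Q,Q'$ meet different components of $R-K$, then $Q\cup Q'$ is dense.
\item Every optimal weighting of $R$ is positive, and one of them, $w$, satisfies $Mw=\rho\one$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Take an optimal weighting of $R[S]$. Scale the weights on $N(x)\cap S$ down so that they sum to $\rho$, and put the remaining weight on $x$. Each neighbourhood in $S\cap N[x]$ then misses weight at most $1-\rho$. Applying this to each vertex of a maximal clique in turn gives the second statement.

(ii) Let $S:=Q\cup Q'$ and $z\notin S$. By symmetry we may assume that $z$ has no neighbour in $Q'\sm K$. It also misses some $x\in Q\sm K$, so $N(z)\cap S\subseteq N(x)$. Thus an optimal $u$ in \eqref{eq:minimax} for $R[S]$ shows that $\rho\le\rho(R[S])$.

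(iii) Suppose that an optimal weighting vanishes at $x$. Then $V\sm\{x\}$ is dense. After subtracting a trivial function, we may assume that $\phi$ is supported on the edges at $x$. Now $\alpha(y):=\phi(xy)$ is null on $(R-x,N(x))$, and it is non-trivial because $\phi$ is. This contradicts $\rho>\lambda_V$.

So there is a positive optimal weighting $w_0$. Let $w$ be optimal in \eqref{eq:minimax}. Then $Mw\le\rho\one$ and $w_0^TMw\ge\rho$, so $Mw=\rho\one$. In particular, $w$ is an optimal weighting.
\end{proof}

If $R$ is not complete, then every edge lies in a dense proper subset, by Lemma~\ref{lem:dense}(i). Any potential on $R$ would then satisfy \eqref{eq:triv}. So in this case \emph{$\phi$ has no potential on $R$.}

Let $\mathcal P$ be the poset of dense sets $S$ with $K\subseteq S\ne V$, ordered by inclusion. A \emph{coherent choice} consists of a potential $p_S$ on each $S\in\mathcal P$, such that $p_{S'}$ extends $p_S$ whenever $S\subseteq S'$.

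\begin{lemma}\label{lem:glue}
If $R$ is neither complete nor of the form $T(k;a,b)$, then there is no coherent choice.
\end{lemma}

\begin{proof}
Suppose that there is one. All maximal cliques lie in $\mathcal P$. We show that $p_Q$ and $p_{Q'}$ agree on $Q\cap Q'$ for any two maximal cliques $Q,Q'$. This gives a potential on $R$, a contradiction.

If $Q\cap Q'$ contains some $x\notin K$, then both cliques lie in $N[x]\in\mathcal P$, and we are done. Otherwise $Q\cap Q'=K$. If the two cliques meet the same component of $R-K$, then they are linked by a sequence of maximal cliques in which consecutive terms share a vertex outside $K$. So the potentials agree on $K$. If they meet different components, then $Q\cup Q'\in\mathcal P$ by Lemma~\ref{lem:dense}(ii) and our hypothesis.
\end{proof}

\subsection{The topology of $\mathcal P$}
The next lemma is the key step.

\begin{lemma}\label{lem:top}
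Suppose that $K=\emptyset$, and that $z^TMz\ge0$ on some $3$-dimensional subspace of $\one^\perp$. Then there is a coherent choice.
\end{lemma}

\begin{proof}
Put $L:=M-\rho\one\one^T$. Let $Y$ be the set of weightings $x$ which have a zero coordinate and satisfy $x^TLx\ge0$.

\smallskip\noindent\emph{Claim 1: $Y$ is simply connected.}
Let $w$ be as in Lemma~\ref{lem:dense}(iii). Then $Lw=0$, so $(w+z)^TL(w+z)=z^TMz$ for all $z\in\one^\perp$. As $w$ lies in the interior of the simplex of weightings, radial projection from $w$ is a homeomorphism between $Y$ and
\[\{z\in\one^\perp:\ \|z\|=1,\ z^TMz\ge0\}.\]
Diagonalise the quadratic form on $\one^\perp$. Shrinking the coordinates with negative eigenvalue to zero, and normalising, is a deformation retraction of this set onto the unit sphere in the remaining coordinates. There are at least three of these, so the claim follows.

\smallskip
For $S\subsetneq V$, let $Y_S$ consist of those $x\in Y$ which are supported in $S$, and let $\partial Y_S:=\bigcup_{S'\subsetneq S}Y_{S'}$.

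\smallskip\noindent\emph{Claim 2: if $S$ is dense, then $Y_S$ is contractible, and otherwise $Y_S$ retracts onto $\partial Y_S$.}
If $S$ is dense, then some weighting $u$ on $S$ satisfies $Lu\ge0$ on $S$. So $u\in Y_S$, and $Y_S$ is star-shaped about $u$.

If $S$ is non-empty and not dense, then \eqref{eq:minimax} gives a weighting $u$ on $S$ with $Lu<0$ on $S$. After a small perturbation, $u$ is positive on $S$. Given $x\in Y_S$, let $t:=\min_{v\in S}x_v/u_v$ and $x':=x-tu$. Then $x'\ge0$, and $x'\ne0$ because $u\notin Y_S$. Moreover,
\[x'^TLx'=x^TLx-t\,u^TL(x+x')\ge0.\]
Normalising $x'$ gives the required retraction. This proves Claim~2.

\smallskip
Let $P$ be the order complex of $\mathcal P$, and let $P_S$ be the subcomplex spanned by the dense subsets of $S$. If $S$ is dense, then $P_S$ is a cone.

We define a continuous map $\Theta\colon Y\to P$ with $\Theta(Y_S)\subseteq P_S$, by induction on $|S|$. Suppose that $\Theta$ has been defined on $\partial Y_S$. If $S$ is not dense, compose with the retraction from Claim~2. If $S$ is dense, then $\Theta$ extends to $Y_S$, because the finite contractible complex $P_S$ is an absolute retract.

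Recall the carrier lemma~\cite[Lemma~10.1]{Bj}. If contractible subspaces are assigned to the simplices of a complex in an inclusion-preserving way, then some continuous map sends each simplex into its subspace, and any two such maps are homotopic. So there is a map $\Psi\colon P\to Y$ which sends each chain with largest element $S$ into $Y_S$. Both $\Theta\Psi$ and the identity send such a chain into $P_S$, so they are homotopic. By Claim~1, $P$ is therefore simply connected.

Finally, consider the pairs $(S,p)$, where $S\in\mathcal P$ and $p$ is a potential on $S$, ordered by extension. If $S\subseteq S'$, then restriction is a bijection from the two potentials on $S'$ to the two on $S$. So the order complex of these pairs is a double cover of $P$. It has a section, and this is a coherent choice.
\end{proof}

\subsection{The structure of $R$}
A \emph{twin class} is a maximal set of vertices with the same closed neighbourhood.

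\begin{lemma}\label{lem:structure}
For some absolute constant $C_0$, one of the following holds.
\begin{enumerate}[label=\rm(\alph*)]
\item $R=K_k$ with $k\le\chi+1$.
\item $R=T(k;a,b)$ with $k\in\{1,2\}$ and $a,b\ge2$.
\item $g$ is even, $K=\emptyset$, $\rho\le3/4$, and $R$ has at most $C_0$ twin classes.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that $R=K_k$ with $k\ge\chi+2$. Given distinct vertices $x,x',y,y'$, take a homomorphism which avoids $x',y'$ and sends some edge $uv$ to $xy$. We may move $u$ to $x'$ and $v$ to $y'$ independently. Comparing the four resulting homomorphisms shows that $xyx'y'$ has alternating sum zero. So $\phi$ has a potential $p$, by Fact~\ref{fact:clique}. Moving a single vertex $v$ gives $d_F(v)(p(x)-p(x'))=0$, so $gp$ is constant. Now any homomorphism gives $2e(F)p=0$. Thus $\phi$ is trivial, a contradiction.

Suppose that $R=T(k;a,b)$. Then $k\ge1$, as $R$ is connected. If $a=1$, then the uniform weighting on $K\cup A$ is optimal, contrary to Lemma~\ref{lem:dense}(iii). So $a,b\ge2$. If $k\ge3$, then potentials on the two maximal cliques differ on $K$ by the constant $0$ or $1/2$. They then combine to a potential on $R$, which is impossible. So (b) holds.

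In all other cases there is no coherent choice, by Lemma~\ref{lem:glue}. If $g$ were odd, we could get one by taking the potential with $gp_S\in[0,1/2)$ on each $S$. If $K$ contained a vertex $x$, we could take the potential with $p_S(x)\in[0,1/2)$. So $g$ is even and $K=\emptyset$.

Suppose that $\rho>3/4$, so that any four vertices have a common neighbour. Fix a vertex $x$ and a potential $p$ on $N[x]$. For each $z\in N(x)$ the set $N[x]\cap N[z]$ is dense, so there is a potential $p_z$ on $N[z]$ with $p_z(x)=p(x)$. If $y\in N(z)\cap N(z')$, then the closed walk $xzyz'$ lies in some closed neighbourhood. It therefore has alternating sum zero, which gives $p_z(y)=p_{z'}(y)$. Every edge lies inside $N(z)$ for some $z\in N(x)$, so we obtain a potential on $R$. This contradiction shows that $\rho\le3/4$.

It remains to bound the number of twin classes. Let $\overline M$ be the adjacency matrix of the complement $\overline R$. For $z\in\one^\perp$ we have $z^TMz=-\|z\|^2-z^T\overline Mz$. So by Lemma~\ref{lem:top}, there is no $4$-dimensional space of vectors with $z^T\overline Mz\le-\|z\|^2$. In particular, no induced subgraph of $\overline R$ has four eigenvalues which are at most $-1$. Hence $\overline R$ is $K_5$-free.

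Twin classes correspond to distinct rows of $\overline M$. Balogh and Bollob\'as~\cite{BB} proved, with an explicit bound, that every $0/1$-matrix with sufficiently many distinct rows has an $m\times m$ submatrix of one of three forms, after permuting rows and columns. These are the identity matrix, its complement, and the triangular all-ones matrix.

So suppose that there are sufficiently many twin classes. By Ramsey's theorem we can find such a submatrix with $m=12$ whose row vertices, and whose column vertices, form independent sets in $\overline R$. The two sets are disjoint, because no row is zero. Thus we have an induced bipartite subgraph of $\overline R$, whose eigenvalues are plus and minus the singular values of the submatrix.

In the first two cases all singular values are at least $1$. In the third, the matrix maps $e_{3i-2}-e_{3i}$ to $e_{3i-2}+e_{3i-1}$ for $i\in[4]$, where we take it to be lower triangular. So it is an isometry on a $4$-dimensional space, and four of its singular values are at least $1$. In each case we have a contradiction.
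\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}\label{sec:finish}
It remains to prove (ii) and (iii). Suppose that $R$ is as in Lemma~\ref{lem:structure}(b) or (c). Let $Q$ be a twin class with $Q\ne K$ and $|Q|\ge\chi$, and fix $x\in Q$. Since $N[x]\in\mathcal P$, there is a potential $p$ on $N[x]$ which satisfies \eqref{eq:triv}. Subtract from $\phi$ the trivial function whose potential is $p-p(x)$ on $Q$ and zero elsewhere. Then $\phi$ is constant on the edges inside $Q$, and for $z\in N(x)\sm Q$ the value $\phi(yz)$ does not depend on $y\in Q$. Do this for each such class in turn. Later steps do not affect these properties for earlier classes.

Now $\phi$ descends to the template $R^\circ$ in which each of these classes is contracted to a looped vertex. Every homomorphism $F\to R^\circ$ lifts to $R$, by sending a vertex of colour $i$ in a fixed $\chi$-colouring to the $i$th vertex of its class. So the function on $R^\circ$ is null. It is non-trivial, because its pull-back is. Hence $R^\circ$ is an edge barrier, and $\rho(R^\circ)\ge\rho$. In case (b) it is a standard template. In case (c) it has at most $C_0\chi$ vertices, and it too has degree at most $3/4$ provided that $\lambda(F)\le3/4$.

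We have shown that every loopless edge barrier of degree greater than $\lambda_V$ can be replaced by an edge barrier of at least the same degree with $O(\chi)$ vertices. Together with Fact~\ref{fact:unloop} and Lemma~\ref{lem:vertex}, this shows that $\lambda(F)$ is attained by a barrier with $O(\chi)$ vertices.

By \eqref{eq:T}, the templates in Lemma~\ref{lem:vertex}(b) and Lemma~\ref{lem:structure}(b) have degree at most $3/4$. So if $\lambda(F)>3/4$, then every loopless barrier of degree close to $\lambda(F)$ is replaced by a complete graph on at most $\chi+1$ vertices. This proves (ii). There are finitely many templates of order at most $C\chi$ and their degrees are rational, so (iii) follows from (i) and (ii).\qed

\medskip
If $g$ is odd, then Lemma~\ref{lem:structure}(c) does not arise, and we obtain the following.

\begin{cor}\label{cor:odd}
Suppose that $F$ has a vertex of odd degree. Then $\lambda(F)$ is the degree of a vertex barrier as in Lemma~\ref{lem:vertex}, or of an edge barrier which is either a standard template or a complete graph on at most $\chi+1$ vertices.
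\end{cor}

\section{Explicit values}\label{sec:examples}

\subsection{Bounding the fractional threshold}
The following two lemmas ensure that $\delta_F^*$ is small in our examples.

\begin{lemma}\label{lem:frac}
We have $\delta_F^*\le\max\{\delta_F^{0+},\delta_F^{vx}\}\le\max\{\delta_F^{0+},\delta_F^e,\lambda_V\}$.
\end{lemma}

\begin{proof}
The second inequality is Lemma~\ref{lem:upper}(i). For the first, let $\delta:=\max\{\delta_F^{0+},\delta_F^{vx}\}$, and let $G$ be large with $\delta(G)\ge(\delta+4\mu)|G|$. Let $y\colon E(G)\to\mathbb R$ have non-negative sum on every copy of $F$. By Farkas' lemma it suffices to show that $y(G)\ge0$.

Delete each edge with $y(e)>0$ independently with probability $\mu$, and choose a random set $U$ of $\lfloor\mu|G|\rfloor$ vertices. For each $x\notin U$, delete fewer than $g$ random edges from $x$ to $U$, so that $g\mid d(x)$. With probability $1-o(1)$, Theorem~\ref{thm:tools}(e) applies and gives a packing. Otherwise take the empty packing.

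An edge with $y(e)>0$ is covered with probability at most $1-\mu$. Any other edge is covered with probability at least $1-\mu^2-o(1)\ge1-\mu$. So the expected weight of the packing, which is non-negative, is at most $(1-\mu)y(G)$.
\end{proof}

\begin{lemma}\label{lem:nearbip}
For all $\chi\ge3$ and $\mu>0$ there is $\eta>0$ with the following property. Suppose that $F$ has a $\chi$-colouring in which all but at most $\eta e(F)$ edges join the first two classes. Then $\delta_F^{0+}\le1-1/(\chi-1)+\mu$.
\end{lemma}

\begin{proof}
Let $W$ be $K_\chi$ with each edge weighted by the number of edges between the corresponding colour classes, scaled so that the heaviest edge has weight $1$. By~\cite[Theorem~1.3]{BDHMM}, $\delta_F^{0+}$ is at most the threshold for $G$ to be a non-negative combination of copies of $W$.

Let $\delta(G)\ge(1-1/(\chi-1)+\mu)n$, where $n=|G|$. Then each edge $e$ lies in $\Omega_{\chi,\mu}(n^{\chi-2})$ copies of $K_\chi$. Place $W$ on each of them with its heaviest edge on $e$, and take the average. These averages are the columns of a matrix $I+Z$, where $Z$ is non-negative with row sums $O_{\chi,\mu}(\eta)$. If the row sums are at most $1/2$, then $(I+Z)^{-1}\one\ge0$, as required.
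\end{proof}

We also record a consequence of Fact~\ref{fact:clique}.

\begin{fact}\label{fact:three}
Let $R$ be $K_k$ with $k\ge4$, or a loopless template $T(2;a,b)$ with $a,b\ge2$. Let $\psi\colon E(R)\to\Q/\Z$ be such that $3\psi$ is constant. Suppose that all $4$-cycles inside cliques have alternating sum zero. In the second case, suppose that this also holds for some $4$-cycle which meets both sides. Then $\psi(xy)=c+p(x)+p(y)$ for some $c$ and $p$ with $3p=0$.
\end{fact}

\begin{proof}
Subtract a constant so that $3\psi=0$, and apply Fact~\ref{fact:clique} to each maximal clique. In the second case, let $K=\{k_1,k_2\}$ and let $p,p'$ be the two potentials. They have the same sum on $K$. So the given cycle has alternating sum $\pm2(p(k_1)-p'(k_1))$, and hence $p=p'$ on $K$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:values}}
If $\delta_F\ne\delta_F^*$, then $\delta_F=\lambda(F)>1-1/(\chi-1)$. By Corollary~\ref{cor:odd} and \eqref{eq:T}, this is one of the listed values. It remains to show that each of them occurs. Throughout, $t$ is a large integer.

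For the value $4/5$, take $F=K_{3,3,3t,3t}$. A homomorphism $F\to K_5$ is non-constant on at most one class, so every edge of $K_5$ receives a multiple of three edges. The function which is $1/3$ on one edge and zero elsewhere is therefore null, and it has no potential. So $\delta_F=\lambda(F)=4/5$, whereas $\delta_F^*\le3/4$ by Lemmas~\ref{lem:frac} and~\ref{lem:nearbip} and Theorem~\ref{thm:tools}(a).

Every other listed value is the degree of a standard template $T=T(k;a,b)$, with $\chi=3$ if $k=1$. We will fix a function $\phi$ on $T$, and call a graph \emph{harmless} if $\phi$ vanishes on all its homomorphic images in $T$. Our graph $F$ will be a disjoint union of harmless graphs, so $\phi$ will be null.

Call a standard template $T'=T(k;a',b')$ a \emph{rival} if $\rho(T')>\rho(T)$. Put $\bar a:=\min\{a',\chi\}$ and $\bar b:=\min\{b',\chi\}$. Then $\max\{\bar a,\bar b\}\ge3$. Since \eqref{eq:T} is increasing in $a$ and $b$, cliques of orders $\bar a$ and $\bar b$ cannot be mapped into different sides of $T$.

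When ruling out barriers, we first remove loops by Fact~\ref{fact:unloop}. We also use the following observation. If $\psi$ is null on a template containing $K_\chi$, then for each component of $F$ the sum of $\psi$ over its image is the same for all homomorphisms.

\medskip\noindent\textbf{Case 1:} \emph{$k=1$ and $\chi=3$.}
Let $\phi$ be $1/3$ on the edges which meet $A$, and zero elsewhere. The image of a complete tripartite graph meets only one side. So such a graph is harmless if its number of edges is divisible by $3$.

Let $\Gamma$ be a $3$-colourable graph with two marked edges $e,f$. Form $\hat\Gamma$ by placing two new triangles on $f$ and one on each unmarked edge. If $\psi$ has the same sum on all triangles, then $\psi(h(\hat\Gamma))$ equals $\psi(h(e))-\psi(h(f))$ plus a constant. For $\phi$ this constant is zero.

Let $\Gamma_0$ be a triangle with two marked edges. Then $\hat\Gamma_0$ is harmless.

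For a rival $T'$, define $\Gamma(T')$ as follows. Start with a $4$-cycle $yuy'u_1$, coloured $1,2,1,3$, and mark $uy$ and $uy'$. Using new vertices, extend $y$ to a clique with colours $1,\dots,\bar a$, and $y'$ to a clique with colours $1,\dots,\bar b$. Join each new vertex of colour $2$ to $u_1$, and each of colour $3$ to $u$.

In a homomorphism to $T$, the marked edges receive different values only if $y$ and $y'$ go to different sides. In that case $u$ and $u_1$ go to $K$, so the two cliques go into different sides, which is impossible. Hence $\hat\Gamma(T')$ is harmless. On the other hand, such a homomorphism to $T'$ does exist.

Let $F$ be the disjoint union of $K_3$, $K_{1,3,6}$, $K_{3,3t,3t}$, $\hat\Gamma_0$ and all the graphs $\hat\Gamma(T')$. Then $g=1$, so trivial functions are constant and $T$ is a barrier.

Let $\psi$ be null on a complete or standard template $R$ with $\rho(R)>\rho(T)$. The component $K_3$ shows that $\psi$ has the same sum on all triangles. Then $\hat\Gamma_0$ shows that $\psi$ is constant on each triangle. So $\psi$ is constant on $R$, where we use $\hat\Gamma(R)$ if $R$ is a rival. A constant null function is trivial.

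Next let $\alpha$ be null on a pair $(R,X)$ of degree greater than $1/2$. Each $z\in X$ has a neighbour $z'\in X$, and $zz'$ lies in a triangle. The component $K_{1,3,6}$ gives $\alpha(z)+3\alpha(z')=\alpha(z)+6\alpha(z')=0$. So $\alpha=0$.

Thus $\lambda_V=1/2$, and $\lambda(F)=\rho(T)$ by Corollary~\ref{cor:odd}. Also $\delta_F^e\le1/2$, since we can cover a given edge by the component $K_3$ and embed the rest by the Erd\H os--Stone theorem. Lemmas~\ref{lem:frac} and~\ref{lem:nearbip} now give $\delta_F^*<4/7\le\rho(T)=\delta_F$.

\medskip\noindent\textbf{Case 2:} \emph{$k=2$ and $\chi\in\{3,4\}$.}
Write $K=\{k_1,k_2\}$. Let $\phi(k_1z)=1/3$ and $\phi(k_2z)=-1/3$ for $z\in A$, and let $\phi$ be zero elsewhere. On each of $K\cup A$ and $K\cup B$ there is a potential $p$ with $3p=0$.

Call a closed walk of length four \emph{twisted} if two opposite vertices are $k_1,k_2$ and the other two lie on different sides. These are exactly the walks with non-zero alternating sum. In particular, $\phi$ is non-trivial. The vertices of a twisted walk have no common neighbour.

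The graph $K_4$ is harmless, as its image meets only one side. Complete tripartite graphs whose class sizes are divisible by $3$ are harmless too. Indeed, if the image meets both sides, then one class is mapped to $k_1$ and another to $k_2$.

Let $\Gamma$ be a $\chi$-coloured graph with a marked $4$-cycle $yuy'v$, coloured $1,2,1,2$. We form $\hat\Gamma$ in three steps.
\begin{itemize}
\item Extend the marked cycle to a copy $H$ of $K_{3,3}$ with classes $\{y,y'',y'\}$ and $\{u,u'',v\}$.
\item Add one vertex joined to all of $H-y'$, and one joined to all of $H-v$.
\item Extend each edge outside $H$ to its own copy of $K_{3,3,3}$, using new vertices.
\end{itemize}
Then $\hat\Gamma$ is $\chi$-colourable, and its degrees are divisible by $3$. Modulo $3$, and writing edges as products of vertices,
\[H\equiv(y'-y)(v-u)+(y''-y)(u-v)+(y''-y)(u''-v)+(y'-y)(u''-u).\]
Each term is an alternating $4$-cycle, and the last three have a common neighbour. So $\hat\Gamma$ is harmless if no homomorphism $\Gamma\to T$ makes the marked cycle twisted.

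Conversely, let $\rho(R)>2/3$. Then every homomorphism $\Gamma\to R$ extends to $\hat\Gamma$: send $y'',u''$ to the images of $y,u$, and map each $K_{3,3,3}$ onto a triangle. Modulo $3$, the image of $\hat\Gamma$ is then the image of the alternating marked cycle. This is zero for the homomorphism given by the colouring. Hence we have the following.
\begin{itemize}
\item[($*$)] Suppose that $\hat\Gamma$ is a component of $F$, that $\psi$ is null on $R$ and that $3\psi$ is constant. Then the marked cycle has alternating sum zero under every homomorphism $\Gamma\to R$.
\end{itemize}

We now define the graphs $\Gamma$. Start with the marked cycle and two vertices $u_1,v_1$ of colour $3$. Join both of them to $y$ and $y'$, and add the edges $uu_1$ and $vv_1$. To \emph{attach} a new vertex of colour $i$, join it to $u_1,v_1$ if $i=2$, and to $u,v$ if $i\ge3$. Consider a homomorphism to $T$ which makes the marked cycle twisted. There are two possibilities.
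\begin{itemize}
\item[(T1)] $y,y'$ go to different sides. Then both $\{u,v\}$ and $\{u_1,v_1\}$ go onto $K$, so all attached vertices go to $A\cup B$.
\item[(T2)] $u,v$ go to different sides. Then so do $u_1,v_1$. So $y,y'$ and all attached vertices go to $K$.
\end{itemize}

For a rival $T'$, form $\Gamma(T')$ by attaching vertices of colours $2,\dots,\bar a$ and making them a clique with $y$, and attaching vertices of colours $2,\dots,\bar b$ and making them a clique with $y'$. Then (T1) is impossible by the choice of $\bar a,\bar b$, and (T2) is impossible because one of the cliques contains a triangle. So $\hat\Gamma(T')$ is harmless. However, some homomorphism $\Gamma(T')\to T'$ makes the marked cycle twisted.

To form $\Gamma_0$, attach $z,z'$ of colours $2,3$ and add the path $yzz'y'$. This rules out (T1). Repeat the whole construction on the same marked cycle, exchanging the pairs $(y,y')$ and $(u,v)$ and the colours $1$ and $2$. This rules out (T2), so $\hat\Gamma_0$ is harmless. Moreover, $\Gamma_0$ has a homomorphism onto the complete graph on $\{y,u,y',v\}$ which fixes these four vertices. It sends $u_1,v_1,z,z'$ to $v,u,y',y$, and acts symmetrically on the other vertices.

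Let $F$ be the disjoint union of $K_{3,3,6}$, $K_{3,3t,3t}$, $\hat\Gamma_0$, all the graphs $\hat\Gamma(T')$ and, if $\chi=4$, a copy of $K_4$. Then $\chi(F)=\chi$, $g=3$, and $T$ is a barrier.

Let $\psi$ be null on $K_4$, $K_5$ or a rival. Consider a clique $\{x,x',z,z'\}$ and put $d(\cdot):=\psi(x\,\cdot)-\psi(x'\,\cdot)$. Moving one vertex of $K_{3,3,6}$ from $x$ to $x'$ gives
\[3d(z)+3d(z')=3d(z)+6d(z')=0.\]
So $3d(z')=0$, and it follows that $3\psi$ is constant. By ($*$) and Fact~\ref{fact:three}, $\psi(xy)=c+p(x)+p(y)$ with $3p=0$. Any homomorphism from $F$ gives $e(F)c=0$, so $\psi$ is trivial.

Next, let $\chi=4$ and let $\alpha$ be null on $(K_4,X)$, where $|X|\ge3$. As above, $K_{3,3,6}$ gives $3\alpha=0$. The vertex $y$ of $\hat\Gamma_0$, with the homomorphism to $K_4$ just described, gives $2\alpha(x)+\alpha(x')=0$ for all distinct $x,x'\in X$. So $\alpha$ is trivial.

By Lemma~\ref{lem:vertex} and Corollary~\ref{cor:odd}, we conclude that $\lambda_V\le2/3$ and $\lambda(F)=\rho(T)$ for both values of $\chi$. We also have $\delta_F^e\le2/3$, by Theorem~\ref{thm:tools}(a) if $\chi=3$ and by using the component $K_4$ if $\chi=4$. Lemmas~\ref{lem:frac} and~\ref{lem:nearbip} give $\delta_F^*<7/10\le\rho(T)=\delta_F$.\qed

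\subsection{Proof of Corollary~\ref{cor:wheel}}
Let the rim have length $2\ell$, so that $g=\gcd(3,\ell)$. We have $\delta_F^{0+}=2/3$ by~\cite{GHS}, and $\delta_F^e,\lambda_V\le2/3$. By Theorem~\ref{thm:main}(i), Corollary~\ref{cor:odd} and Fact~\ref{fact:unloop}, it suffices to show that every null function $\psi$ on $K_4$, or on a loopless template $T(2;a,b)$ with $a,b\ge2$, is trivial.

Let $x,x'$ be common neighbours of an edge $zz'$, and put $d(\cdot):=\psi(x\,\cdot)-\psi(x'\,\cdot)$. Map the hub to $z$ and the rim alternately to $z'$ and $x$. Moving one rim vertex from $x$ to $x'$ gives $d(z)+2d(z')=0$, and by symmetry $2d(z)+d(z')=0$. So $d(z)=d(z')$ and $3d(z)=0$.

Fact~\ref{fact:three} now gives $\psi(xy)=c+p(x)+p(y)$ with $3p=0$. Mapping the hub to an arbitrary vertex $z$ shows that $e(F)c+2\ell p(z)=0$. If $3\mid\ell$, then $g=3$ and $e(F)c=0$. Otherwise $p$ is constant, and hence so is $\psi$. In both cases $\psi$ is trivial.\qed

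\section{Concluding remarks}

Theorem~\ref{thm:main} determines $\delta_F$ once $\delta_F^*$ is known. It does not determine $\delta_F^*$, which remains open even for $F=K_4$.

For $\chi\in\{3,4\}$ and graphs $F$ in which all degrees are even, we have shown that the set of exceptional values is finite, but we have not listed it. Any value not covered by the templates of Corollary~\ref{cor:odd} comes from Lemma~\ref{lem:structure}(c). Our bound on $C_0$ relies on Ramsey's theorem and is far too large for a direct search. A classification of the graphs which satisfy the eigenvalue condition in that lemma should lead to the complete list.

\end{document}
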